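\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\title{Invertible motives of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem*{ques*}{Question}
\newtheorem*{rmk*}{Remark}
\newtheorem*{ex*}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
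\newcommand{\A}{\mathbb A}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\Laz}{\mathbb L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\tG}{\widetilde G}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\BW}{\mathrm{BW}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\NChow}{\mathrm{NChow}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KGL}{\mathrm{KGL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\maketitle

\begin{abstract}
For a field of odd characteristic containing $\sqrt2$, we embed the Witt group of even-dimensional quadratic forms into the Picard group of integral Chow motives. The embedding lifts to motivic spectra. Its realization in localizing motives extends Tabuada's embedding of the Brauer group to the even Brauer--Wall group, and answers a question of Ramzi.
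\end{abstract}

\section*{Introduction}
A central simple algebra $A$ over a field $k$ is invertible up to Morita equivalence. Its localizing motive $\cU(A)$ is therefore an invertible object in the category $\Mot_k$ of $k$-linear motives. No information is lost in the process:

\begin{thm*}[{\cite[Theorem 9.1]{Tab}, \cite{Ram}}]
For every field $k$, the homomorphism $\Br(k)\to\Pic(\Mot_k)$ is injective. More generally, $H^2_{\text{\'et}}(X,\mathbb G_m)\to\Pic(\Mot_X)$ is injective for every qcqs scheme $X$.
\end{thm*}

At the end of \cite{Ram}, Ramzi asks whether Azumaya algebras and suspensions of the unit generate the whole Picard group, or at least that of the thick subcategory generated by smooth proper schemes.

There is a reason to expect the Brauer group to be part of something larger. In characteristic different from $2$, its $2$-torsion is a single layer $I^2(k)/I^3(k)$ of the Witt ring $W(k)$, where $I(k)$ is the ideal of even-dimensional quadratic forms. Likewise, $K$-theory is only the first of the Morava $K$-theories $K(n)$. Lavrenov and Sechin matched the two sequences:

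\begin{thm*}[\cite{LS}]
If $k$ has characteristic $0$, then $I^{n+1}(k)/I^{n+2}(k)$ embeds naturally in the Picard group of $K(n)$-motives over $k$ at the prime $2$.
\end{thm*}

These results treat one layer at a time, each in its own category. At infinite height one finds classical Chow motives, and there the invertible summands used above are not available. The Chow motive of an anisotropic conic is indecomposable, and even the sign character of a quadratic extension $k'$ splits off $\Spec k'$ only after inverting $2$.

\begin{ques*}
Can the Witt group itself be realized by invertible Chow motives, with integral coefficients?
\end{ques*}

Our main result is that in odd characteristic it can. We write $\SH(k)$ for the category of motivic spectra and $\Chow(k)$ for that of integral Chow motives.

\begin{mainthm}\label{thm:A}
Let $k$ be a field of odd characteristic in which $2$ is a square. There is a homomorphism $\Gamma\colon I(k)\to\Pic(\SH(k))$, natural in $k$, whose values are summands of sums of Tate twists of smooth projective varieties. The induced homomorphism
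$$I(k)\longrightarrow\Pic(\Chow(k))$$
is injective, and remains so after reducing coefficients modulo $2$.
\end{mainthm}

Each $\Gamma(q)$ has order dividing $4$, and it becomes trivial over exactly those extensions of $k$ over which $q$ is hyperbolic.

\begin{rmk*}
The hypothesis on $2$ holds whenever $k\supset\F_{p^2}$, and it is only used to descend the coefficients to $\Z$. With coefficients in $\Z_2[\zeta_p]$, we embed the whole Grothendieck--Witt group of \emph{any} field of odd characteristic $p$ (Theorem~\ref{thm:inj}). Thus a quadratic form is determined up to isometry by an invertible Chow motive, and orthogonal sums correspond to tensor products.
\end{rmk*}

Being a motivic spectrum, $\Gamma(q)$ has other realizations. In localizing motives, we recover the motives of Clifford algebras and find new ones next to them. Let $\BW^+(k)$ be the even part of the Brauer--Wall group, an extension of $k^\times/k^{\times2}$ by $\Br(k)$.

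\begin{mainthm}\label{thm:B}
For $k$ as above, the realization $\Gamma_K\colon I(k)\to\Pic(\Mot_k)$ has kernel $I^3(k)$, and sends $q\in I^2(k)$ to the motive of its Clifford invariant. It extends the embedding of $\Br(k)$ to an embedding
$$\BW^+(k)\hookrightarrow\Pic(\Mot_k).$$
If $q$ has nontrivial discriminant, then $\Gamma_K(q)$ is not of the form $\Sigma^n\cU(A)$.
\end{mainthm}

So both parts of Ramzi's question have a negative answer, even for motives that have finite order and are summands of smooth projective varieties.\footnote{Without these two requirements a counterexample is much cheaper, see Remark~\ref{rmk:sphere}.} At the intermediate heights, the chromatic filtration cuts out the $I$-adic one:

\begin{mainthm}\label{thm:C}
For $k$ as above and $n\geq1$, the $K(n)$-motive of $\Gamma(q)$ is trivial if and only if $q\in I^{n+2}(k)$.
\end{mainthm}

The idea is to take the motive of the Gauss sum $\sum_x\psi(q(x))$, where $\psi$ is an additive character of $\F_p$. This is the $\psi$-part of the variety $y^p-y=q(x)$. As a number, the Gauss sum only knows the rank and discriminant of $q$, and the same is true of its motive with rational coefficients. But the projector onto the $\psi$-part has denominator $p$, so there is no need to invert $2$. We show that an unramified cohomology class then detects every anisotropic Pfister form, and additivity does the rest. Finally, we glue this $2$-adic motive to the discriminant character.

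\begin{ex*}
Let $k=\overline\F_p(t_1,\dots,t_r)$ with $r\geq2$ and let $q=\bigotimes_i\langle1,-t_i\rangle$. Then $\Gamma(q)$ is an integral Chow motive of order exactly $2$. It is trivial over $\bar k$, trivial after inverting $2$, and trivial at every height $n\leq r-2$. For $r=2$, its localizing motive is that of the quaternion algebra $(t_1,t_2)$.
\end{ex*}

The construction needs odd characteristic. We do not compute any of these Picard groups in full, and we obtain no new element of $\Pic(\Mot_k)$ when $k$ is separably closed.

\subsection*{Related work}
The closest results are the two theorems quoted above. Quadratic forms also give invertible \emph{mixed} motives, namely the reduced motives of affine quadrics, studied by Hu, Bachmann and Vishik \cite{Hu,Bac,BV,Vis}. These embed $\GW(k)$ in a Picard group as a set, but the embedding is not additive, as the introduction of \cite{LS} points out.

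That Gauss sums define a character of the Witt group goes back to Weil \cite{Wei}. Kontsevich and Soibelman consider a version of this character with values in a Grothendieck ring of varieties \cite[Section 5]{KS}. Otsubo and Yamazaki \cite{OY} study the invertible Chow motives cut out of Artin--Schreier curves, with coefficients in characteristic $0$. For forms of rank one over finite fields, our motives are $2$-adic models of theirs. The unramified class we use is of a kind familiar from Ch\^atelet surfaces and from \cite{CTO}.

\subsection*{Conventions}
Unless stated otherwise, $k$ is a field of odd characteristic $p$. Quadratic forms are nondegenerate, and $\Hyp$ is the hyperbolic plane. We work in homotopy categories throughout. A \emph{tensor category} is an essentially small, idempotent complete, additive symmetric monoidal category, and $\Pic$ denotes the group of isomorphism classes of invertible objects. We write $H^j(F)$ for the Galois cohomology of a field $F$ with $\Z/2$-coefficients.

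\section{Preliminaries}
This section contains some formal facts about changing coefficients, followed by what we need about motives and quadratic forms.

\subsection{Coefficients}
\begin{nota}
For a tensor category $\cC$ and a commutative ring $R$, let $\cC_R$ be obtained by tensoring the morphism groups with $R$ and idempotent completing.

Let $\zeta$ be a primitive $p$th root of unity in $\overline\Q_2$, let $\Lambda=\Z_2[\zeta]$, and let $\kappa=\Lambda/2$ be its residue field. The extension $\Lambda/\Z_2$ is unramified, with Galois group generated by $\sigma\colon\zeta\mapsto\zeta^2$.
\end{nota}

\begin{lm}\label{lm:local}
Let $L$ be an invertible object of a tensor category in which $\End(\one)$ is local. The following are equivalent:
\begin{enumerate}
\item $L\cong\one$;
\item some composite $\one\to L\to\one$ is a unit;
\item there are maps $f\colon L\to\one$ and $g\colon L^{-1}\to\one$ such that $f\otimes g$ is a unit.
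\end{enumerate}
\end{lm}
\begin{proof}
Clearly (1) implies (3), and (3) implies (2) because $f\otimes g=f\circ(L\otimes g)$. If (2) holds, then $\one$ is a summand of $L$, which is indecomposable since $\End(L)=\End(\one)$.
\end{proof}

\begin{lm}\label{lm:descent}
Let $\cC$ be a tensor category. Suppose that $E=\End(\one)$ has a ring map to $\Z$ whose kernel is a nil ideal killed by a power of $2$. Then:
\begin{enumerate}
\item $\Pic(\cC_{\Q_2})\to\Pic(\cC_{\Lambda[1/2]})$ is injective;
\item $\Pic(\cC_{\Z_2})\to\Pic(\cC_\Lambda)^\sigma$ is an isomorphism;
\item $\Pic(\cC)\to\Pic(\cC_{\Z_2})\times_{\Pic(\cC_{\Q_2})}\Pic(\cC_{\Z[1/2]})$ is an isomorphism.
\end{enumerate}
\end{lm}
\begin{proof}
Write $E_R=E\otimes R$. We have $E[1/2]=\Z[1/2]$, and $E_{\Z_2}\to E_\Lambda$ is a finite \'etale extension of henselian local rings with finite residue fields.

After an extension of coefficients, every composite $\one\to L\to\one$ is a linear combination of composites defined before the extension. Lemma~\ref{lm:local} therefore gives (1) and the injectivity in (2).

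For the rest, view $\cC_R$ as the category of finitely generated projective objects among additive presheaves of $R$-modules on $\cC$. This property of a presheaf amounts to finite presentation and flatness, so it descends along faithfully flat extensions of $R$.

An element of $\Pic(\cC_\Lambda)^\sigma$ is represented by an object $L$ with a $\sigma$-semilinear automorphism $\varphi$. For $d=[\Lambda:\Z_2]$, the automorphism $\varphi^d$ is a unit of $E_\Lambda$. It commutes with $\varphi$, so it lies in $E_{\Z_2}^\times$. The norm $E_\Lambda^\times\to E_{\Z_2}^\times$ is surjective by Hensel's lemma, so after rescaling $\varphi$ we have $\varphi^d=1$. By Galois descent, $L$ comes from $\cC_{\Z_2}$. The descended object is invertible, since $L^{-1}$ descends with the inverse descent datum. This proves (2).

Finally, an abelian group is the same thing as a $\Z_2$-module and a $\Z[1/2]$-module together with an isomorphism over $\Q_2$ \cite[Tag 05E5]{Stacks}. Since $\Z\to\Z_2\times\Z[1/2]$ is faithfully flat, this gives an equivalence of tensor categories
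$$\cC\simeq\cC_{\Z_2}\times_{\cC_{\Q_2}}\cC_{\Z[1/2]}.$$
Hence the map in (3) is surjective, with kernel $\Q_2^\times/(\Z_2^\times\cdot\Z[1/2]^\times)=1$.
\end{proof}

\subsection{Motives and their realizations}
\begin{nota}
Let $\cS$ be the category of compact objects of $\SH(k)$. We write $[Y]=\Sigma^\infty Y_+$ for a smooth $k$-scheme $Y$, and $T=\Sigma^\infty(\mathbb P^1,\infty)$. Let $\cP\subset\cS$ be the full subcategory of summands of finite sums of objects $T^i\otimes[Y]$, with $i\in\Z$ and $Y$ smooth and projective.
\end{nota}

By Morel's theorem, $\End(\one)=\GW(k)$ in $\cS$ (\cite{Mor}, see also \cite[Theorem 10.12]{BH}). As $-1$ is a sum of two squares in $k$, the kernel of the rank is a nil ideal killed by $4$. So Lemma~\ref{lm:descent} applies to $\cP$.

Let $E$ be one of the ring spectra $H\Z$, $\KGL$, $\MGL$. By duality, the maps of $E$-modules $E\otimes[X]\to E\otimes[Y]$ between smooth projective varieties are the $E$-cohomological correspondences, with their usual composition \cite{Deg,TabV}. Thus $E\otimes-$ defines a tensor functor from $\cP$ to pure $E$-motives.
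\begin{itemize}
\item For $H\Z$ the target is $\Chow(k)$, taken covariantly, so that $\Hom(\one,[Y])=\CH_0(Y)$.
\item For $\KGL$ it is the category $\NChow(k)$ of $K_0$-motives, and $T$ is sent to $\one$. This is the full subcategory of $\Mot_k$ on the summands of the $\cU(Y)$ with $Y$ smooth projective, because $\cU(Y)$ is self-dual and $\one$ corepresents $K$-theory \cite[Section 5]{HSS}.
\item For $\MGL$ it is the category of cobordism motives, whose graded morphism groups are modules over the Lazard ring $\Laz$. Let $\Laz\to\F_2[v_n^{\pm1}]$ classify the formal group law with $[2](t)=v_nt^{2^n}$, where $v_n$ has dimension $2^n-1$. Base change along this map gives \emph{$K(n)$-motives}.
\end{itemize}

\begin{lm}\label{lm:torsor}
Let $f\colon Y\to X$ be a torsor under a finite group $D$, with $X$ smooth of finite type over $k$, and let $R$ be a ring in which $N=|D|$ is invertible. In $\cS_R$, the map $f$ identifies the $D$-invariant summand of $[Y]$ with $[X]$.
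\end{lm}
\begin{proof}
We may take $R=\Z[1/N]$ and work in $\SH(k)[1/N]$. Our map is the image of the corresponding map in $\SH(X)[1/N]$ under the left adjoint to pullback. Equivalences in $\SH(X)$ are detected at points \cite[Proposition B.3]{BH}, so we may assume that the base is a field $F$ of characteristic $p$ and $X=\Spec F$.

Let $t\colon\one\to[Y]$ be the transfer. By base change, $tf=\sum_{g\in D}g$, so $f$ is a split monomorphism on the invariant summand. The element $ft\in\GW(F)$ has rank $N$, and the kernel of the rank is nil. So $ft$ is invertible in $\GW(F)[1/N]$, and $f$ is also a split epimorphism.
\end{proof}

\subsection{Quadratic forms}
Our references are \cite{Lam,EKM}. The group $I^r(k)$ is additively generated by the $r$-fold Pfister forms $\pi=\bigotimes_{i=1}^r\langle1,-a_i\rangle$. We write $(\pi)=(a_1)\cup\dots\cup(a_r)\in H^r(k)$, and $d\colon I(k)/I^2(k)\cong k^\times/k^{\times2}$ for the signed discriminant. We use the following results.
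\begin{enumerate}
\item[(Q1)] A Pfister form $\pi$ is isotropic if and only if it is hyperbolic, if and only if $(\pi)=0$. The last equivalence uses \cite{Voe}.
\item[(Q2)] Let $\phi$ be a \emph{neighbour} of an $r$-fold Pfister form $\pi$ with $r\geq2$, that is, a form of dimension $>2^{r-1}$ similar to a subform of $\pi$. An anisotropic $r$-fold Pfister form which becomes hyperbolic over the function field of the quadric $\phi=0$ is isometric to $\pi$. This follows from the Cassels--Pfister subform theorem, since a neighbour determines its Pfister form \cite[Chapter X]{Lam}.
\item[(Q3)] Every nonzero $q\in I(k)$ becomes Witt equivalent, over some field extension, to a scalar multiple of an anisotropic $r$-fold Pfister form with $r\geq1$ \cite{Kne}. If $q\notin I^{n+2}(k)$, one can take $r\leq n+1$ (\cite{OVV}, \cite[Section 40]{EKM}).
\item[(Q4)] The Clifford algebra defines a homomorphism $I(k)\to\BW^+(k)$ lifting $d$. Its restriction $c\colon I^2(k)\to\Br(k)$ sends the norm form of a quaternion algebra to the class of that algebra \cite[Chapter V]{Lam}. By Merkurjev's theorem, the kernel of $c$ is $I^3(k)$.
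\end{enumerate}

\section{Gauss motives}
In this section we construct the motives and prove Theorem~\ref{thm:A}. We work with coefficients in $\Lambda$ until the last step.

\begin{nota}
Let $e=\frac1p\sum_{a\in\F_p}\zeta^{-a}[a]\in\Lambda[\F_p]$. If $\F_p$ acts on an object $M$ of $\cS$, or on an abelian group $M$, we let $M^\psi$ denote the image of $e$ after extending coefficients to $\Lambda$. It is zero if the action is trivial.
\end{nota}

Since $\Lambda$ is flat, $(-)^\psi$ is exact on abelian groups. By the Yoneda lemma, if one term of an equivariant exact triangle in $\cS$ has zero $\psi$-part, then the map between the other two is an isomorphism on $\psi$-parts.

\begin{defn}
For a quadratic space $(V,q)$ over $k$, let
$$X_q=\{(x,y)\in V\times\A^1: y^p-y=q(x)\}.$$
This is an $\F_p$-torsor over $V$, the action being by translation on $y$. The \emph{Gauss motive} of $q$ is $G(q)=[X_q]^\psi\in\cS_\Lambda$.
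\end{defn}

\begin{lm}\label{lm:hyp}
We have $G(\Hyp^m)\cong T^m$. Moreover, write $\Hyp^m=\sum_{i=1}^m u_iv_i$ and let $L=\{u=0,\ y=0\}\subset X_{\Hyp^m}$. Then $K_0(X_{\Hyp^m})^\psi\cong\Lambda$ is generated by the projection of $[\cO_L]$.
\end{lm}
\begin{proof}
Put $X=X_{\Hyp^m}$. The closed subscheme $Z=\{u=0\}$ is the disjoint union of the $p$ translates of $L\cong\A^m$, and the $u_i$ trivialize its normal bundle equivariantly. Its complement $U$ is an affine space bundle over $(\A^m\smallsetminus0)\times\A^1$ via $(u,y)$. So the invariant map $u\colon U\to\A^m\smallsetminus0$ is a motivic equivalence, and $[U]^\psi=0$. Homotopy purity \cite{MV} now gives
$$[X]^\psi\cong(T^m\otimes[Z])^\psi\cong T^m.$$
The second claim follows from the exact sequence $K_0(Z)\to K_0(X)\to K_0(U)$.
\end{proof}

For $a\in k^\times$, let $C_a$ be the smooth projective curve with affine equation $ax^2=y^p-y$.

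\begin{prop}\label{prop:gauss}
We have $G(q\perp q')\cong G(q)\otimes G(q')$. If $q=\langle a_1,\dots,a_n\rangle$, then $G(q)$ is the summand of $[C_{a_1}\times\dots\times C_{a_n}]$ cut out by $e^{\otimes n}$. The assignment $q\mapsto G(q)$ defines a homomorphism
$$G\colon\GW(k)\to\Pic(\cP_\Lambda),$$
natural in $k$.
\end{prop}
\begin{proof}
The map
$$X_q\times X_{q'}\to X_{q\perp q'},\qquad(x,y,x',y')\mapsto(x,x',y+y')$$
is a torsor under the antidiagonal subgroup of $\F_p\times\F_p$. The idempotent $e\otimes e$ is the product of $e\otimes1$ with the averaging idempotent of that subgroup. So the first claim follows from Lemma~\ref{lm:torsor}.

Since $p$ is odd, $C_a\smallsetminus X_{\langle a\rangle}$ is a single rational point. The group $\F_p$ acts trivially on its tangent line, because $k^\times$ has no $p$-torsion. By purity, $G(\langle a\rangle)\to[C_a]^\psi$ is an isomorphism, and the second claim follows.

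In particular $G(q)$ lies in $\cP_\Lambda$. As $q\perp-q\cong\Hyp^n$, Lemma~\ref{lm:hyp} shows that $G(-q)\otimes T^{-n}$ is an inverse.
\end{proof}

\begin{nota}
For $q$ of dimension $2m$, put $\tG(q)=G(q)\otimes T^{-m}$. This depends only on the Witt class of $q$, and defines a homomorphism $\tG\colon I(k)\to\Pic(\cP_\Lambda)$.
\end{nota}

We come to injectivity. The following computation is what survives at the prime $2$.

\begin{lm}\label{lm:theta}
Let $q=b\pi$, where $b\in k^\times$ and $\pi$ is an anisotropic $r$-fold Pfister form with $r\geq1$. Let $F$ be a finite extension of $k(X_q)$ of odd degree, and put
$$\theta_a=(\pi)\cup(y+a)\in H^{r+1}(F),\qquad a\in\F_p.$$
\begin{enumerate}
\item The class $\theta_0+\theta_1$ is unramified at every discrete valuation of $F$ trivial on $k$.
\item If $S\subset\F_p$ is nonempty and proper, then $\sum_{a\in S}\theta_a\neq0$.
\end{enumerate}
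\end{lm}
\begin{proof}
Write $f=y^p-y=\prod_a(y+a)$, so that $f=q(x)$ in $F$.

(1) The residue of $\theta_0+\theta_1$ at a valuation $v$ is $v(y)+v(y+1)$ times the image of $(\pi)$ in the cohomology of the residue field. Suppose that $v(y)+v(y+1)$ is odd. Then $v(y)\geq0$, since otherwise $v(y)=v(y+1)$. So at most one of the $y+a$ has nonzero valuation, and it follows that $v(f)$ is odd. Rescale $x$ by a power of a uniformizer to obtain an integral vector $x'$ with nonzero reduction. Then $v(q(x'))$ is odd, hence positive. Thus $q$ is isotropic over the residue field, and $(\pi)$ vanishes there by (Q1).

(2) Restriction along an extension of odd degree is injective, so we may assume $F=k(X_q)$. This is the function field over $k(y)$ of the quadric defined by $b\pi\perp\langle-f\rangle$, a neighbour of $\pi\otimes\langle1,-bf\rangle$.

Let $g=\prod_{a\in S}(y+a)$. The class $(\pi)\cup(g)\in H^{r+1}(k(y))$ has residue $(\pi)\neq0$ at $y=-a$ for $a\in S$. So $\pi\otimes\langle1,-g\rangle$ is anisotropic over $k(y)$. If $(\pi)\cup(g)$ vanished over $F$, then (Q1) and (Q2) would give
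$$(\pi)\cup(g)=(\pi)\cup(bf)\quad\text{in }H^{r+1}(k(y)).$$
Taking residues at $y=-a$ for some $a\notin S$ would give $(\pi)=0$, a contradiction.
\end{proof}

This yields a first form of the main theorem, with no hypothesis on $k$ beyond its characteristic.

\begin{thm}\label{thm:inj}
For every field $k$ of odd characteristic, the homomorphism
$$\GW(k)\to\Pic(\Chow(k)_\kappa)$$
induced by $G$ is injective.
\end{thm}
\begin{proof}
An element of rank $n$ has Gauss motive whose square is $T^n$ over $\bar k$. So an element of the kernel has rank $0$, and we must show that $\tG(q)$ is nontrivial in $\Chow(k)_\kappa$ for $0\neq q\in I(k)$. By naturality and (Q3), we may assume that $q=b\pi$ is as in Lemma~\ref{lm:theta}, of dimension $2m\geq2$.

Diagonalize $q$ and let $P$ be the product of curves from Proposition~\ref{prop:gauss}. Its function field $F$ has degree $p^{2m-1}$ over $k(X_q)$. An element $g\in\F_p^{2m}$ sends $y$ to $y+|g|$, where $|g|$ is the sum of the coordinates of $g$.

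Suppose that $G(q)\cong T^m$ in $\Chow(k)_\kappa$. Since $\Hom(\one,T^m)=0$ over $F$, the idempotent $e^{\otimes2m}$ kills $\CH_0(P_F)\otimes\kappa$. Applying it to the generic point $\eta\in P(F)$, we get
$$\sum_g\zeta^{-|g|}[g\eta]=0\quad\text{in }\CH_0(P_F)\otimes\kappa.$$
The class $\theta=\theta_0+\theta_1$ is unramified, and $P$ is smooth and projective. So evaluation of $\theta$ defines a homomorphism $\CH_0(P_F)\to H^{r+1}(F)$ \cite{Mer}. It sends $[g\eta]$ to $g^*\theta=\theta_{|g|}+\theta_{|g|+1}$. As $p=1$ in $\kappa$, we obtain
$$0=\sum_{a\in\F_p}\zeta^{-a}(\theta_a+\theta_{a+1})=(1+\zeta)\sum_{a\in\F_p}\zeta^{-a}\theta_a\quad\text{in }H^{r+1}(F)\otimes\kappa.$$
By Lemma~\ref{lm:theta}(2), every $\F_2$-linear relation between the $\theta_a$ has all its coefficients equal. The same then holds for $\kappa$-linear relations. This contradicts the fact that $\zeta\neq1$ in $\kappa$.
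\end{proof}

To obtain integral coefficients, we need to know what happens when $2$ is inverted.

\begin{nota}
For $a\in k^\times$ let $k_a=k[s]/(s^2-a)$, and let $\chi_a\in\cP_{\Z[1/2]}$ be the summand of $[\Spec k_a]$ on which $s\mapsto-s$ acts by $-1$.
\end{nota}

We have $\chi_1\cong\one$. Lemma~\ref{lm:torsor}, applied to $\Spec k_a\times\Spec k_b\to\Spec k_{ab}$, gives $\chi_a\otimes\chi_b\cong\chi_{ab}$. So $\chi$ is a homomorphism $k^\times/k^{\times2}\to\Pic(\cP_{\Z[1/2]})$.

\begin{lm}\label{lm:rational}
For $q\in I(k)$, we have $\tG(q)\cong\chi_{d(q)}$ in $\cP_{\Lambda[1/2]}$.
\end{lm}
\begin{proof}
In this category $\End(\one)$ is the field $\Lambda[1/2]$. So the involution $x\mapsto-x$ acts on $G(\langle1\rangle)$ by a sign $\varepsilon$. We claim that $\varepsilon=-1$.

Write $x^2-x'^2=uv$ with $u=x+x'$ and $v=x-x'$. The isomorphism $G(\langle1\rangle)\otimes G(\langle-1\rangle)\cong G(\Hyp)$ shows that $(u,v)\mapsto(-v,-u)$ acts by $\varepsilon$ on $G(\Hyp)\cong T$, hence on the nonzero group $\CH^1(X_\Hyp)^\psi[1/2]$. Now $\CH^1(X_\Hyp)$ is generated by the lines $\ell_a=\{u=0,\ y=a\}$ for $a\in\F_p$. The involution sends $\ell_a$ to $\ell'_a=\{v=0,\ y=a\}$, and $\ell_a+\ell_a'$ is the divisor of $y-a$. This proves the claim.

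The map $X_{\langle1\rangle}\times\Spec k_a\to X_{\langle a\rangle}$ given by $(x,y,s)\mapsto(x/s,y)$ is a torsor under $(x,s)\mapsto(-x,-s)$. By Lemma~\ref{lm:torsor} and the claim, $G(\langle a\rangle)\cong G(\langle1\rangle)\otimes\chi_a$. In particular $T\cong G(\langle1\rangle)^{\otimes2}\otimes\chi_{-1}$. Hence $\tG(\langle a_1,\dots,a_{2m}\rangle)\cong\chi_{(-1)^ma_1\cdots a_{2m}}$.
\end{proof}

\begin{cor}\label{cor:integral}
Suppose that $2$ is a square in $k$. There is a unique homomorphism $\Gamma\colon I(k)\to\Pic(\cP)$ such that
$$\Gamma(q)_\Lambda\cong\tG(q)\qquad\text{and}\qquad\Gamma(q)_{\Z[1/2]}\cong\chi_{d(q)}.$$
It is natural in $k$.
\end{cor}
\begin{proof}
The isomorphism $X_q\to X_{\langle2\rangle q}$ given by $(x,y)\mapsto(x,2y)$ turns translation by $a$ into translation by $2a$. So it turns $\sigma(e)$ into $e$, and $\sigma G(q)\cong G(\langle2\rangle q)\cong G(q)$. By Lemma~\ref{lm:descent}(2), $\tG$ comes from a unique homomorphism to $\Pic(\cP_{\Z_2})$. By Lemmas~\ref{lm:rational} and~\ref{lm:descent}(1), this homomorphism agrees with $\chi_{d(-)}$ over $\Q_2$. Lemma~\ref{lm:descent}(3) gives existence and uniqueness, and uniqueness gives naturality.
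\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $\Gamma$ from Corollary~\ref{cor:integral}. If $\Gamma(q)$ is trivial in $\Chow(k)$ or in $\Chow(k)_{\F_2}$, then $\tG(q)$ is trivial in $\Chow(k)_\kappa$. So $q=0$ by Theorem~\ref{thm:inj}.
\end{proof}

\section{Realizations}
\subsection{Localizing motives}
We use a subscript $K$ for realizations in $\NChow(k)\subset\Mot_k$. The key case is that of a quaternion algebra.

\begin{prop}\label{prop:quat}
Let $A$ be a quaternion algebra over $k$ with norm form $\pi$. Then $G_K(\pi)\cong\cU(A)$ in $\NChow(k)_\Lambda$.
\end{prop}
\begin{proof}
Let $q=\pm\pi$ and $X=X_q\subset A\times\A^1$. For $Y$ smooth and projective, Proposition~\ref{prop:gauss} gives
$$\Hom(G_K(q),\cU(Y))\cong K_0(X\times Y)^\psi.$$
This identification is made by flat pullbacks in the first variable. So it commutes with pushforward along $Y\to\Spec k$, with restriction to points of $Y$, and with field extensions.

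Let $Q$ be the conic parametrizing two-dimensional right ideals $J\subset A$. By \cite[\S8.4]{Qui}, $\cU(Q)\cong\one\oplus\cU(A)$, where $\cU(A)$ is the kernel of the pushforward $\cU(Q)\to\one$. Over $\bar k$, this summand is generated by $\cO(-1)$. Consider
$$Z=\{(x,0,J): x\in J\}\subset X\times Q.$$
The projection $\rho\colon Z\to X$ is birational onto the normal quadric cone $\{y=0\}$. Over $\bar k$, the scheme $Z$ is the total space of $\cO(-1)^{\oplus2}$ on $\mathbb P^1$, so $\cO_Z$ has no higher cohomology. Hence $R\rho_*\cO_Z=\cO_X/y$, whose class in $K_0(X)$ is zero. It follows that $[\cO_Z]$ defines a map
$$f_\pm\colon G_K(\pm\pi)\to\cU(A).$$

We claim that $f_\pm$ is an isomorphism over $\bar k$. Restriction to a point $J\in Q(\bar k)$ is an isomorphism $\cU(A_{\bar k})\to\one$. Its composite with $f_\pm$ is given by the structure sheaf of $J\times\{0\}$, and $J$ is a maximal isotropic subspace for $q$. By Lemma~\ref{lm:hyp}, this class generates $\Hom(G_K(q)_{\bar k},\one)\cong\Lambda$, which proves the claim.

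The source and target of $f_+\otimes f_-$ are both isomorphic to $\one$. So this map is an element of $\Lambda$, and it is a unit because it is one over $\bar k$. Since $\cU(A)^{\otimes2}\cong\one$, Lemma~\ref{lm:local} shows that $G_K(\pi)\otimes\cU(A)$ is trivial, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For a central simple algebra $A$, extension and restriction of scalars give maps $\one\to\cU(A)\to\one$ with composite $\dim_kA$. So $\cU(A)$ becomes trivial when $\dim_kA$ is inverted.

Let $A$ and $\pi$ be as in Proposition~\ref{prop:quat}. The motives $\Gamma_K(\pi)$ and $\cU(A)$ agree over $\Lambda$, and both are trivial over $\Z[1/2]$. By Lemma~\ref{lm:descent} for $\NChow(k)$, they are isomorphic. Norm forms generate $I^2(k)$, so
$$\Gamma_K(q)\cong\cU(c(q))\qquad\text{for all }q\in I^2(k).$$

Suppose now that $q\in I(k)$ and $\Gamma_K(q)\cong\Sigma^n\cU(A)$ for a central simple algebra $A$. After tensoring morphism groups with $\Q$, we get $\chi_{d(q)}\cong\Sigma^n\one$. Over $\bar k$ this reads $\one\cong\Sigma^n\one$, so $n=0$ because fields have no negative $K$-theory. If $d(q)$ is not a square, then $\Hom(\one,\chi_{d(q)})$ is the anti-invariant part of $K_0(k_{d(q)})\otimes\Q$, which is zero. Hence $d(q)$ is trivial. This proves the last assertion.

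In particular the kernel of $\Gamma_K$ is contained in $I^2(k)$. It equals $I^3(k)$ by Tabuada's theorem and (Q4). Also by (Q4), $\BW^+(k)$ is the pushout of $I(k)\leftarrow I^2(k)\to\Br(k)$. So $\Gamma_K$ and $\cU$ combine to a homomorphism $\BW^+(k)\to\Pic(\Mot_k)$. Its kernel lies in $\Br(k)$ by the previous paragraph, and is therefore zero.
\end{proof}

\begin{rmk}\label{rmk:sphere}
If one only wants an invertible motive which is not of the form $\Sigma^n\cU(A)$, a representation sphere will do, as in \cite{Hu}. This works in any characteristic. Let $k'/k$ be a separable quadratic extension, $B=\cU(k')$, and $L=\operatorname{cofib}(\one\to B)$. Let $N$ be the cofiber of the evaluation $L\otimes L^\vee\to\one$. Modulo the thick ideal generated by $B$ we have $L\cong\Sigma\one$, so $N$ lies in this ideal. Over $k'$ we have $L\cong\one$, so $B\otimes N=0$. Thus $N\otimes N=0$, and $N=0$ since it is dualizable. So $L$ is invertible. Rationally it is the sign character, and the argument above applies.
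\end{rmk}

\subsection{Morava motives}
For $M\in\cS_\Lambda$, let $\Omega^*(M)$ and $\CH^*(M)$ denote $\MGL^{2*,*}(M)$ and $H\Z^{2*,*}(M)$, with coefficients extended to $\Lambda$. Since $p$ is invertible in $\Lambda$, the Hopkins--Morel--Hoyois theorem and the resulting slice spectral sequence give
$$\Omega^*(\one)=\Laz\otimes\Lambda,\qquad\Omega^*([Y])\otimes_\Laz\Z\cong\CH^*([Y]),\qquad\Omega^i([Y])=0\ \text{ for }i>\dim Y$$
for every smooth variety $Y$ (\cite[Section 8]{Hoy}, see also \cite{LT}). By the graded Nakayama lemma, if $M$ is a summand of a Tate twist of $[Y]$, then any homogeneous lifts of generators of $\CH^*(M)$ generate $\Omega^*(M)$ over $\Laz\otimes\Lambda$.

\begin{defn}
For $q\in I(k)$, let $D(q)\subset\Laz\otimes\Lambda$ be the image of
$$\deg\colon\Omega^*(\tG(q))\to\Omega^*(\tG(q)_{\bar k})\cong\Laz\otimes\Lambda.$$
It is a homogeneous ideal, independent of the trivialization of $\tG(q)_{\bar k}$.
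\end{defn}

By Lemma~\ref{lm:local}, $\tG(q)$ is trivial in $K(n)$-motives with coefficients in $\kappa$ if and only if both $D(q)$ and $D(-q)$ have nonzero image in $\kappa[v_n^{\pm1}]$. In the same way, it is trivial in $\Chow(k)_\kappa$ if and only if both ideals contain a unit of $\Lambda$.

\begin{thm}\label{thm:morava}
Let $k$ be any field of odd characteristic, $q\in I(k)$ and $n\geq1$. The $K(n)$-motive of $\tG(q)$ is trivial if and only if $q\in I^{n+2}(k)$.
\end{thm}
\begin{proof}
Suppose first that $q\notin I^{n+2}(k)$. By (Q3), we may assume that $q$ is a scalar multiple of an anisotropic Pfister form of dimension $2m$, with $1\leq m\leq2^n$. By Theorem~\ref{thm:inj}, after possibly replacing $q$ with $-q$, the part of $D(q)$ of dimension $0$ lies in $2\Lambda$.

We have $\CH^{-j}(\tG(q))=\CH^{m-j}(G(q))$. Recall that $G(q)$ is a summand of a product of projective curves, and that $\CH^0$ and $\CH^1$ of this product inject into their counterparts over $\bar k$. Since $G(q)_{\bar k}\cong T^m$, we get $\CH^0(G(q))=0$, and also $\CH^1(G(q))=0$ if $m\geq2$. So $D(q)$ is generated by homogeneous elements of dimensions
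$$0\leq j\leq\max(0,m-2)<2^n-1.$$
Those of dimension $0$ lie in $2\Lambda$, and $\kappa[v_n^{\pm1}]$ vanishes in dimensions strictly between $0$ and $2^n-1$. So $D(q)$ maps to zero, and the $K(n)$-motive is nontrivial.

For the converse, it suffices to show that $D(q)$ has nonzero image when $q=\pm\pi$ and $\pi$ is an $(n+2)$-fold Pfister form. Put $s=2^n$, and let $Q$ be the smooth quadric of dimension $2s-1$ defined by a subform of $\pi$. By (Q1), $q$ is hyperbolic over $k(Q)$, so $\CH^0(\tG(q)_{k(Q)})\cong\Lambda$. Taking closures of cycles, extend a generator to a class in
$$\CH^m(X_q\times Q)^\psi=\CH^0(\tG(q)\otimes[Q]),$$
and lift this class to $z\in\Omega^0(\tG(q)\otimes[Q])$. Over $\bar k$, the element $z$ corresponds to a class $\xi\in\Omega^0([Q_{\bar k}])$ whose image in $\CH^0([Q_{\bar k}])=\Lambda$ is a unit.

The Chow groups of $Q_{\bar k}$, and hence its cobordism, are generated by the powers $h^0,\dots,h^{s-1}$ of the hyperplane class and by linear subspaces of dimension less than $s$. The latter are killed by $h^s$. Therefore
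$$\xi h^s=\sum_{i=0}^{s-1}a_ih^{s+i},$$
where $a_i\in\Laz\otimes\Lambda$ has dimension $i$ and $a_0$ is a unit. Pushing $zh^s$ forward along $Q\to\Spec k$, we find
$$\sum_{i=0}^{s-1}a_i\,[Q_{s-1-i}]\in D(q),$$
where $[Q_j]\in\Laz\otimes\Lambda$ now denotes the cobordism class of a smooth quadric of dimension $j$.

Consider this element in $\kappa[v_n^{\pm1}]$. The terms with $0<i<s-1$ vanish for dimension reasons. The term with $i=s-1$ vanishes because $[Q_0]=2$. Finally, $[Q_{s-1}]$ is the pushforward from $\mathbb P^s$ of $c_1(\cO(2))=v_n\,c_1(\cO(1))^s$, so it equals $v_n$. Our element thus maps to $a_0v_n\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Lemma~\ref{lm:local}, an invertible $K(n)$-motive is trivial if and only if it becomes so after extending coefficients from $\F_2$ to $\kappa$. Now apply Theorem~\ref{thm:morava}.
\end{proof}

Three questions are left open by these results.

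\begin{ques}
Does $\Pic(\Chow(\mathbb C(t)))$ have torsion? Over $\overline\F_p$, the motive $G(\langle1\rangle)$ is a square root of $T$. Hodge theory forbids such a square root in characteristic $0$, so our construction has no direct analogue there.
\end{ques}

\begin{ques}
For $k$ as in Theorem~\ref{thm:A}, is $\BW^+(k)$ the whole torsion subgroup of the kernel of $\Pic(\Mot_k)\to\Pic(\Mot_{\bar k})$?
\end{ques}

\begin{ques}
The variety $X_q$ makes sense for a quadratic bundle over any $\F_p$-scheme $S$. Does $G$ refine to a map of spectra from the connective Grothendieck--Witt theory of $S$ to a Picard spectrum, and how much of $\GW(S)$ does it detect?
\end{ques}

\end{document}
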